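\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\dR}{\mathbb R}
\newcommand{\dE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfy}{\mathbf y}
\newcommand{\bfk}{\mathbf k}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfz}{\mathbf z}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\TAP}{\mathrm{TAP}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title[The Bray--Moore formula for the quenched TAP complexity]{The Bray--Moore formula for the quenched TAP complexity\\ of the Sherrington--Kirkpatrick model}
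\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the typical number of solutions of the Thouless--Anderson--Palmer (TAP) equations of the Sherrington--Kirkpatrick model, both just below the critical temperature and at low temperature. With probability exponentially close to one, this number is $\exp(N\Sigma_\BM+o(N))$, where $\Sigma_\BM>0$ is the complexity predicted by Bray and Moore in 1980. Local maxima alone reach this exponent. On an open interval of free-energy levels, we identify the quenched complexity with the Legendre transform of the Bray--Moore potential, which breaks supersymmetry. The same formula counts the replica-symmetric critical points of the generalized TAP free energy.

The proof is a second moment argument, based on the fact that conditioning on one solution does not increase the annealed complexity. At the remaining temperatures, it reduces the Bray--Moore formula to a property of an explicit one-dimensional integral.
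\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

Below its critical temperature, the Sherrington--Kirkpatrick (SK) model is expected to have exponentially many metastable states. We compute their number for a typical realization of the disorder.

Fix $\beta>1$. Let $J$ be an $N\times N$ GOE matrix whose entries have variance $\beta^2/N$ off the diagonal and $2\beta^2/N$ on it. The Hamiltonian $\frac12\langle\bfm,J\bfm\rangle$ then has covariance function $\xi(t)=\beta^2t^2/2$. Throughout, $m$, $g$ and $\varphi$ denote the following functions of a real variable $y$:
\[
m=\tanh y,\qquad g=1-m^2,\qquad \varphi=\log(2\cosh y)-\tfrac12ym .
\]
We identify $\bfm\in(-1,1)^N$ with $\bfy\in\dR^N$ through $m_i=\tanh y_i$, and set $q_\bfm=\|\bfm\|^2/N$ and $\chi_\bfm=1-q_\bfm$. The free energy of Thouless, Anderson and Palmer \cite{TAP} is
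\[
F(\bfm)=\frac12\langle\bfm,J\bfm\rangle+\sum_{i=1}^N\bigl(\log(2\cosh y_i)-y_im_i\bigr)+\frac{N\beta^2}{4}\chi_\bfm^2 .
\]
Its critical points, the \emph{TAP states}, are the solutions of
\begin{equation}\label{eq:TAP}
J\bfm=\bfk(\bfm),\qquad \bfk(\bfm):=\bfy+\beta^2\chi_\bfm\bfm .
\end{equation}
Let $\mc N$ be their number, and let $\mc N_\ve(f)$ count those with $|F(\bfm)/N-f|<\ve$. We write $\mc N^{\max}$ and $\mc N^{\max}_\ve(f)$ when only strict local maxima are counted.

\subsection{Main results}

For $0<v<\beta^2$, $\Delta>0$ and $u\in\dR$, write $q=v/\beta^2$ and set
\begin{equation}\label{def:Theta}
\Theta_u(v,\Delta)=\inf_{\lambda\in\dR}\Bigl\{-\lambda q-\Delta(1-q)-\frac{\Delta^2}{2\beta^2}+\log\int e^{\lambda m^2+u\varphi-\frac{(y-\Delta m)^2}{2v}}\frac{\dd y}{\sqrt{2\pi v}}\Bigr\}.
\end{equation}
The \emph{Bray--Moore complexity} \cite{BM} is
\[
\Sigma_\BM(\beta)=\sup_{0<v<\beta^2,\ \Delta>0}\Theta_0(v,\Delta).
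\]
An event holds \emph{with overwhelming probability} if its probability is at least $1-e^{-\gamma N}$ for some $\gamma>0$ and all large $N$. We denote by $\Phi$ the standard Gaussian distribution function.

\begin{theorem}[Total quenched complexity]\label{th:total}
There exist $1<\beta_0\le\beta_1<\infty$ such that, for every $\beta\in(1,\beta_0)\cup(\beta_1,\infty)$ and $\delta>0$, with overwhelming probability,
\[
e^{N(\Sigma_\BM(\beta)-\delta)}\le\mc N^{\max}\le\mc N\le e^{N(\Sigma_\BM(\beta)+\delta)} .
\]
Moreover $\Sigma_\BM(\beta)\sim\frac8{81}(\beta-1)^6$ as $\beta\downarrow1$, and
\[
\lim_{\beta\to\infty}\Sigma_\BM(\beta)=\max_d\{\log(2\Phi(d))-d^2/2\}=0.199\ldots
\]
\end{theorem}

For these $\beta$, we show that $\Theta_0$ has a unique maximizer $(v_*,\Delta_*)$ and that it is nondegenerate. For small $u$, we define the \emph{Bray--Moore potential} as the nearby local maximum
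\begin{equation}\label{def:Lambda}
\Lambda(u)=\max_{(v,\Delta)\text{ near }(v_*,\Delta_*)}\Bigl\{\Theta_u(v,\Delta)+\frac{u\beta^2}4(1-q^2)\Bigr\}.
\end{equation}

\begin{theorem}[Quenched complexity at a given level]\label{th:level}
Let $\beta\in(1,\beta_0)\cup(\beta_1,\infty)$. There is $u_0>0$ such that $\Lambda$ is analytic with $\Lambda''>0$ on $(-u_0,u_0)$, and the following holds on the open interval $D=\Lambda'((-u_0,u_0))$. For $f\in D$,
\[
\Sigma(f):=\inf_{|u|<u_0}\bigl(\Lambda(u)-uf\bigr)>0 ,
\]
and for every $\delta>0$ and every small enough $\ve>0$, with overwhelming probability,
\begin{equation}\label{eq:level}
e^{N(\Sigma(f)-\delta)}\le\mc N^{\max}_\ve(f)\le\mc N_\ve(f)\le e^{N(\Sigma(f)+\delta)} .
\end{equation}
\end{theorem}

The generalized TAP free energy $F_\TAP$ of Chen, Panchenko and Subag \cite{CPS} is an infimum over probability measures $\zeta$ on $[q_\bfm,1]$, and $F$ is the value at $\zeta=\delta_{q_\bfm}$. Call $\bfm$ \emph{replica symmetric} if this Dirac mass is the minimizer.

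\begin{corollary}\label{cor:gen}
After decreasing $\beta_0$ and $u_0$ and increasing $\beta_1$, the bounds \eqref{eq:level} also hold for the replica-symmetric local maxima and critical points of $F_\TAP$.
\end{corollary}

Boursier \cite[Conjecture 2]{Bou1} proposed a supersymmetric Legendre formula for the quenched complexity of $F_\TAP$, and later reinterpreted it as a large-deviation exponent \cite{Bou2}. That formula is nonpositive, as one sees by taking the dual parameter equal to $0$. On $D$, the typical count is therefore exponentially larger than it predicts. The count of replica-symmetric states is still a Legendre transform, but of a different function.

\begin{remark}
Almost surely, all TAP states are nondegenerate. Khovanskii's bound \cite{Kho} then gives $\log\mc N\le CN^2$, so Theorems~\ref{th:total} and~\ref{th:level} also give the limits of $\frac1N\dE\log\mc N$ and $\frac1N\dE\log(1+\mc N_\ve(f))$. By the Morse inequalities, there are at least $\mc N^{\max}-1$ saddles with one unstable direction, so these have total complexity $\Sigma_\BM$ as well.
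\end{remark}

\subsection{Literature on the TAP complexity}

\subsubsection{Physics background}
Bray and Moore \cite{BM} obtained \eqref{def:Theta} from an annealed computation, and argued with replicas that it is also the typical value away from the equilibrium end of the spectrum. Its zero-temperature limit is the count of one-flip stable configurations by Tanaka and Edwards \cite{TE}. The Bray--Moore saddle point breaks the BRST supersymmetry, and its validity was questioned for this reason \cite{CGPM,CLPR}. Aspelmeier, Bray and Moore \cite{ABM} and Parisi and Rizzo \cite{PR} traced the breaking to an isolated zero eigenvalue of the Hessian, along which maxima and saddles pair up. Quenched computations are in \cite{MLC,DL}. Our results confirm the Bray--Moore prediction in two temperature ranges, and the isolated eigenvalue plays a central part in the proof.

\subsubsection{Rigorous approaches}
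For spherical pure $p$-spin models, the annealed complexity \cite{ABC} was shown to be typical by a second moment argument \cite{Sub,SZ}. For Ising TAP functionals, Fan, Mei and Montanari \cite{FMM} proved Kac--Rice upper bounds in a planted model, and Belius, Concetti and Genovese \cite{BCG} justified the determinant in the Bray--Moore computation. Boursier \cite{Bou1} computed annealed and conditional annealed counts of supersymmetric states. Boursier \cite{Bou2} and Pei \cite{Pei} found the probability that a TAP state exists above the equilibrium level, where there are typically none. For one-flip stable spin configurations we refer to \cite{ADLO,MSS,DGZ,MW}. To our knowledge, the typical growth rate of $\mc N$ had not been determined at any $\beta>1$.

\subsection{Perspectives}

We do not treat $\beta\in[\beta_0,\beta_1]$, and our constants $\beta_0,\beta_1$ are not explicit. The probabilistic argument applies at every $\beta>1$ satisfying Assumption~\ref{ass}, which concerns a one-dimensional integral with five parameters. We expect this assumption to hold for all $\beta>1$. Levels close to equilibrium, where replica symmetry breaking is predicted \cite{MLC,DL}, are outside the scope of the paper. So are the critical points of $F_\TAP$ that are not replica symmetric.

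\subsection{Outline of the proof and plan of the paper}

\step{Section \ref{sec:annealed}: the upper bound.}
The Kac--Rice formula bounds the mean number of TAP states by the Bray--Moore expression.

\step{Section \ref{sec:cond}: the lower bound.}
Two difficulties arise. First, Bray--Moore states have a zero mode, so a small change of $J$ can destroy them. We tilt the count towards a slightly larger self-overlap. An exact identity shows that the zero mode then becomes strictly negative, and the Gaussian comparison method of Celentano, Fan and Mei \cite{CFM} gives concavity on a macroscopic ball.

Second, we need a second moment bound. As in \cite[Section 3]{Bou1}, we condition on the gradient at one point. For the SK model this only translates the single-site integral, by a vector $x\in\dR^2$ depending on the site. If no translation increases the complexity, the two moments match at exponential scale. Since the states are stable, Gaussian concentration turns this into an overwhelming probability, in the spirit of Frieze \cite{Fri}.

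\step{Section \ref{sec:var}: the variational problem.}
The single-site integral is a Gaussian mass of the weighted plane curve $y\mapsto(y-\Delta m,\Delta m)$. Projecting the curve on a line gives bounds that are uniform in $x$. They reduce the problem to an expansion to sixth order near $\beta=1$, and to a monotonicity property of truncated Gaussian means at $\beta=\infty$.

\subsection{Notation}
\begin{itemize}
\item A bar denotes an average over sites, as in $\overline{ym}=\frac1N\sum_iy_im_i$. We write $G=\mathrm{diag}(g_i)$ and $\nu(\psi)=\int\psi\,\dd\nu$.
\item $\tilde J$ is an independent copy of $J$, and $\bfz$ is a standard Gaussian vector in $\dR^N$.
\item $o_\eta(1)$ denotes a quantity that tends to $0$ as $N\to\infty$ and then $\eta\to0$.
\end{itemize}

\section{The annealed computation}\label{sec:annealed}

\subsection{Statement of the upper bound}

For $v>0$, $\Delta,c\in\dR$ and $x=(x_1,x_2)\in\dR^2$, define
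\begin{align}
w_{v,\Delta}(y,x_1)&=\frac1{\sqrt{2\pi v}}\exp\Bigl(-\frac{(y-\Delta m-x_1)^2}{2v}-\Delta g-\frac{\Delta^2}{2\beta^2}\Bigr),\notag\\
A_u(v,\Delta,c,x)&=\log\int w_{v,\Delta}(y,x_1)\exp\Bigl(\frac c2\Bigl[\frac{\Delta^2}{\beta^2}-\frac{(\Delta m-x_2)^2}v\Bigr]+u\varphi\Bigr)\dd y,\label{def:A}
\end{align}
and write $A=A_0$. The substitution $\lambda=\Delta-c\Delta^2/(2v)$ shows that $\Theta_u(v,\Delta)=\inf_cA_u(v,\Delta,c,0)$. Let $\nu$ be the probability measure proportional to the integrand of \eqref{def:A} at $x=0$. The map $c\mapsto A_u(v,\Delta,c,0)$ is strictly convex. For $0<v<\beta^2$ and $\Delta>0$, its minimizer $c_u(v,\Delta)$ exists, is analytic, and is characterized by $\nu(m^2)=q$. Finally, for $0<v\le\beta^2$ and $\Delta>0$, set
\[
\overline\Theta(v,\Delta)=\inf_{0\le c\le4}\ \sup_{x\in\dR^2}A(v,\Delta,c,x).
\]

\begin{assumption}\label{ass}
The function $A(\cdot,\cdot,\cdot,0)$ has a nondegenerate critical point $(v_*,\Delta_*,c_*)$ in $(0,\beta^2)\times(0,\infty)\times(0,4)$, with value $\Sigma_*>0$ and associated measure $\nu_*$, such that:
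\begin{enumerate}[label=(\alph*)]
\item (Strict Plefka condition.) $\beta^2\nu_*(g^2)<1$.
\item (Centering.) For some $\gamma_*>0$ and all $x\in\dR^2$, $A(v_*,\Delta_*,c_*,x)\le\Sigma_*-\gamma_*\min(|x|^2,1)$.
\item (Global optimality.) For every neighborhood $K$ of $(v_*,\Delta_*)$, $\sup_{(v,\Delta)\notin K}\overline\Theta(v,\Delta)<\Sigma_*$.
\end{enumerate}
\end{assumption}

This assumption is verified in Section~\ref{sec:var}. It is in force in Sections~\ref{sec:annealed} and~\ref{sec:cond}.

Since $\Theta_0\le\overline\Theta$, the point $(v_*,\Delta_*)$ is the unique maximizer of $\Theta_0$, and $\Sigma_*=\Sigma_\BM(\beta)$. The Hessian of $\Theta_0$ there is a Schur complement of that of $A$, so it is nondegenerate. Set
\[
T(q)=T_{u,\kappa}(q)=\frac{u\beta^2}4(1-q^2)+\kappa q ,
\]
and let $K$ be a small compact neighborhood of $(v_*,\Delta_*)$. For $(u,\kappa)$ small, $\Theta_u+T$ has a unique maximizer on $K$, which depends analytically on $(u,\kappa)$. Let $\nu_{u,\kappa}$ be the associated measure. At this maximizer, put
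\[
\Sigma_{u,\kappa}=\Theta_u-u\,\nu_{u,\kappa}(\varphi),\qquad f_{u,\kappa}=\nu_{u,\kappa}(\varphi)+\frac{\beta^2}4(1-q^2).
\]
By the envelope theorem,
\begin{equation}\label{eq:env}
f_{u,0}=\Lambda'(u),\qquad\Sigma_{u,0}=\Lambda(u)-u\Lambda'(u).
\end{equation}
Moreover $\Lambda''(0)\ge\partial_u^2\Theta_u(v_*,\Delta_*)|_{u=0}>0$. Indeed, the middle term is the variance under $\nu_*$ of the residual of $\varphi$ after linear regression on $m^2$.

\begin{proposition}[Upper bound]\label{prop:upper}
For $|u|$ small enough and every $\delta>0$, with overwhelming probability,
\[
\sum_{\bfm\ne0:\ \nabla F(\bfm)=0}e^{uF(\bfm)}\le e^{N(\Lambda(u)+\delta)} .
\]
\end{proposition}

\subsection{Gaussian identities}

For $\bfa\in\dR^N$, the vector $J\bfa$ has covariance $\frac{\beta^2}N(\|\bfa\|^2I+\bfa\bfa^\top)$. Hence
\begin{equation}\label{eq:Ja}
J\bfa\overset d=\beta N^{-1/2}\|\bfa\|\,\bfz+\omega\bfa,\qquad\omega\sim\mc N(0,\beta^2/N)\text{ independent of }\bfz .
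\end{equation}
Let $p_\bfm$ be the density of $J\bfm$, and let $\bfk=\bfk(\bfm)$ and $v=\beta^2q_\bfm$. Integrating over $\omega$ gives
\[
p_\bfm(\bfk)=2^{-1/2}(2\pi v)^{-N/2}\max_\omega\exp\Bigl(-\frac{\|\bfk-\omega\bfm\|^2}{2v}-\frac{N\omega^2}{2\beta^2}\Bigr).
\]
Writing the maximizer as $\omega=\beta^2\chi_\bfm+\Delta$, we obtain
\begin{equation}\label{eq:density}
e^{N\beta^2\chi_\bfm^2/2}p_\bfm(\bfk)=2^{-1/2}\prod_{i=1}^Nw_{v,\Delta}(y_i,0),\qquad v=\beta^2q_\bfm,\quad\Delta=\frac{\overline{ym}-v\chi_\bfm}{2q_\bfm}.
\end{equation}
Let $P$ be the projection on $\bfm^\perp$. Conditionally on $J\bfm=\mathbf b$,
\begin{equation}\label{eq:condJ}
J\overset d=P\tilde JP+\frac{\mathbf b\bfm^\top+\bfm\mathbf b^\top}{\|\bfm\|^2}-\frac{\langle\bfm,\mathbf b\rangle}{\|\bfm\|^4}\bfm\bfm^\top .
\end{equation}
We also record that
\begin{align}
\nabla^2F(\bfm)&=J-G^{-1}-\beta^2\chi_\bfm I+\frac{2\beta^2}N\bfm\bfm^\top,\label{eq:Hess}\\
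\frac{F(\bfm)}N&=\overline\varphi+\frac{\beta^2}4(1-q_\bfm^2)+\frac{\langle\bfm,\nabla F(\bfm)\rangle}{2N}.\label{eq:value}
\end{align}
Under \eqref{eq:condJ}, the matrix $-G^{1/2}\nabla^2F(\bfm)G^{1/2}$ differs by a matrix of rank at most $2$ from
\begin{equation}\label{def:M}
M(g)=I-G^{1/2}\bigl(\tilde J-\beta^2\overline g\,I\bigr)G^{1/2}.
\end{equation}

\subsection{Upper bound on the complexity}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
\step{Step 1: Kac--Rice formula.}
Let $L=2\beta+\frac12(\beta-1)^2$. With overwhelming probability $\|J\|\le L$, and then every nonzero TAP state lies in
\[
\mc D=\{\bfm\ne0:\|\bfk(\bfm)\|\le L\|\bfm\|\}.
\]
The numbers $y_i$ and $m_i$ have the same sign and $|y_i|\ge|m_i|$. So on $\mc D$ we have $\|\bfy\|\le L\sqrt N$ and $1+\beta^2\chi_\bfm\le L$, which gives $\beta^2q_\bfm\ge\frac12(\beta-1)^2$.

By Markov's inequality, it suffices to bound the expected sum over $\mc D$. By the Kac--Rice formula \cite[Chapter 6]{AW}, \eqref{eq:value} and $\dd\bfm=\det G\,\dd\bfy$, this expectation is
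\begin{equation}\label{eq:KR}
\int_{\mc D}e^{uN(\overline\varphi+\frac{\beta^2}4(1-q_\bfm^2))}\,\dE\bigl[|\det(G\nabla^2F(\bfm))|\bigm|J\bfm=\bfk\bigr]\,p_\bfm(\bfk)\,\dd\bfy .
\end{equation}
The first factor is at most $e^{C|u|N}$. By Lemma~\ref{lem:detupper}, uniformly on $\mc D$ and for every $B\ge0$, the second is at most
\begin{equation}\label{eq:detB}
\exp\Bigl(\frac{N(\beta^2\chi_\bfm-B)^2}{2\beta^2}+o(N)\Bigr)\prod_i(1+Bg_i).
\end{equation}

\step{Step 2: decoupling the sites.}
On $\mc D$, the pair $(v,\Delta)$ of \eqref{eq:density} stays in a compact subset of $(0,\beta^2]\times\dR$. Split $\mc D$ into $O(N^2)$ cells on which it varies by at most $1/N$. Freezing it on a cell changes all exponents by $O(1)$.

If $\Delta\le0$, take $B=-\Delta$. By \eqref{eq:density} and \eqref{eq:detB}, the cell contributes at most
\[
e^{C|u|N+o(N)}\Bigl(\int(1-\Delta g)e^{-\frac{(y-\Delta m)^2}{2v}}\frac{\dd y}{\sqrt{2\pi v}}\Bigr)^N=e^{C|u|N+o(N)} .
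\]

If $\Delta>0$, take $B=0$. On the cell, $\sum_i(\Delta^2/\beta^2-\Delta^2m_i^2/v)=O(1)$, so we may insert the factor containing $c$ in \eqref{def:A} and then integrate over $\dR^N$. If $(v,\Delta)\in K$, we take $c=c_u(v,\Delta)$ and get at most $e^{N\Lambda(u)+o(N)}$. Otherwise we optimize over $c\in[0,4]$ and get at most $e^{N(\overline\Theta(v,\Delta)+C|u|)+o(N)}$. Since $\Lambda(0)=\Sigma_*>0$, Assumption~\ref{ass}(c) shows that the cells in $K$ dominate for small $|u|$.
\end{proof}

\section{The conditional annealed computation}\label{sec:cond}

\subsection{Statement of the lower bound}

\begin{proposition}[Lower bound]\label{prop:lower}
Let $|u|$ and $\kappa>0$ be small enough, and let $\delta>0$. With overwhelming probability, $F$ has at least $e^{N(\Sigma_{u,\kappa}-\delta)}$ strict local maxima $\bfm$ such that $|F(\bfm)/N-f_{u,\kappa}|\le\delta$ and $\frac1N\sum_i\delta_{m_i}$ is within Wasserstein distance $\delta$ of the law of $m$ under $\nu_{u,\kappa}$.
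\end{proposition}

In this section $\nu=\nu_{u,\kappa}$. For $\eta>0$, let $\mc T$ be the set of $\bfy$ whose empirical measure is within $2$-Wasserstein distance $\eta$ of $\nu$. We take $u,\kappa,\eta$ so small that $\beta^2\overline{g^2}$ and $q_\bfm+\eta^2$ are bounded away from $1$ on $\mc T$. Let $\mathsf K$ be the density of $\eta\bfz$, multiplied by the indicator of the ball of radius $2\eta\sqrt N$. We apply the second moment method to the smoothed count
\[
\mc V=\int_{\mc T}e^{N\beta^2\chi_\bfm^2/2}\,\mathsf K(\nabla F(\bfm))\,\dd\bfy .
\]

\subsection{Optimality consequences}

The quantity $S$ below controls the isolated eigenvalue of the Hessian. Its vanishing at $\kappa=0$ is the zero mode of \cite{ABM,PR}.

\begin{lemma}\label{lem:id}
Let $(v,\Delta,c)$ be the parameters of $\nu$. Set $q=v/\beta^2$, $\chi=1-q$, $\Delta_\pm=\Delta\pm uv/2$, and
\[
\tau=\frac{\Delta}{\Delta_-}\bigl(2v-(1+c)\Delta\bigr),\qquad W=y+\tau m .
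\]
Then $\nu(m^2)=q$, $\nu(ym)=v\chi+2\Delta q$, and
\begin{equation}\label{eq:S}
S:=\nu(gW^2)-2\tau q-\nu(ym)+2vq=-\frac{2vq\kappa}{\Delta_-}.
\end{equation}
If $u=\kappa=0$, then in addition
\begin{equation}\label{eq:Plefka}
q\bigl(1-\beta^2\nu(g^2)\bigr)=\Delta\bigl[(1-c)\nu(gm^2)+\nu(m^3(m-gW))\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Stationarity of $A_u+T$ in $c$ and $\Delta$ gives the first two identities. Stationarity in $v$ gives
\begin{equation}\label{eq:statv}
\nu((y-\Delta m)^2)+c\Delta^2q=v-2vq(\kappa-uv/2).
\end{equation}
Since $g'=-2mg$ and $\varphi'=\frac12(m-gy)$, the logarithmic derivative of the density of $\nu$ is $(\Delta_-gW-y+\Delta_+m)/v$. Integrating by parts,
\begin{equation}\label{eq:Stein}
\Delta_-\,\nu(\psi gW)=\nu(\psi\,(y-\Delta_+m))-v\,\nu(\psi')
\end{equation}
for Lipschitz $\psi$. Taking $\psi=m$, and then $\psi=y$ together with \eqref{eq:statv}, we find
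\[
\nu(mgW)=q,\qquad\nu(ygW)=\nu(ym)+\tau q-2vq-\frac{2vq\kappa}{\Delta_-}.
\]
This proves \eqref{eq:S}.

Now let $u=\kappa=0$. The identity $\nu(mgW)=q$ gives $\nu(mg(y-\Delta m))=q-(2v-c\Delta)\nu(gm^2)$. Hence \eqref{eq:Stein} with $\psi=mg$ reads
\[
q-v\nu(g^2)=\Delta[\nu(mg^2W)-c\,\nu(gm^2)].
\]
Finally $\nu(mg^2W)=q-\nu(m^3gW)$ and $q=\nu(gm^2)+\nu(m^4)$, which gives \eqref{eq:Plefka}.
\end{proof}

\subsection{Local concavity}

\begin{lemma}\label{lem:good}
Let $\kappa>0$. There are $\rho,\gamma>0$ such that the following holds for all small $\eta$. Call $\bfm$ \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item $\nabla^2F(\bfm')\preceq-\gamma I$ for every $\bfm'\in(-1,1)^N$ with $\|\bfm'-\bfm\|\le\rho\sqrt N$;
\item $|\det(G\nabla^2F(\bfm))|\ge\exp(N\beta^2\chi_\bfm^2/2-\eta N)$.
\end{enumerate}
Conditionally on $\nabla F(\bfm)=\bfe$, the point $\bfm$ is good with probability tending to $1$, uniformly in $\bfy\in\mc T$ and $\|\bfe\|\le2\eta\sqrt N$.
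\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:id} and set $\mathsf p=1-\beta^2\nu(g^2)>0$. In this proof, $o(1)$ refers to $N\to\infty$ followed by $\rho,\eta\to0$.

Write a unit vector as $\bfa=\bfa^\perp+\alpha\bfm/\sqrt N$ with $\bfa^\perp\perp\bfm$. By \eqref{eq:condJ} with $\mathbf b=\bfk+\bfe$, and \eqref{eq:Hess},
\begin{multline}\label{eq:form}
\langle\bfa,\nabla^2F(\bfm')\bfa\rangle=\langle\bfa^\perp,\tilde J\bfa^\perp\rangle+\frac{2\alpha}{\sqrt N}\sum_iW_ia_i-\sum_i\frac{a_i^2}{1-m_i'^2}\\
-\beta^2\chi\|\bfa^\perp\|^2+\alpha^2\bigl(S-\nu(gW^2)\bigr)+o(1).
\end{multline}
To bound the supremum over $(\bfa,\bfm')$, Lemma~\ref{lem:SF} lets us replace the first term by $2\beta N^{-1/2}\|\bfa^\perp\|\langle\bfz,\bfa^\perp\rangle$. We may then replace $\langle\bfz,\bfa^\perp\rangle$ by $\langle\bfz,\bfa\rangle$, since $\langle\bfz,\bfm\rangle/N\to0$.

For $\vartheta\in(0,\frac12)$, let $\tilde g=g/(1-\vartheta g)$, viewed as a Lipschitz function of $m\in[-1,1]$. Then $1/g=1/\tilde g+\vartheta$. Set $b_i=\beta\|\bfa^\perp\|z_i+\alpha W_i$. Completing the square,
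\[
\frac2{\sqrt N}\sum_ib_ia_i-\sum_i\frac{a_i^2}{1-m_i'^2}\le-\vartheta+\frac1N\sum_i\tilde g(m_i')b_i^2 .
\]
We have $\overline{|m'-m|}\le\rho$, and the empirical laws of $z_i^2$ and $W_i^2$ are asymptotically uniformly integrable. So replacing $m_i'$ by $m_i$ in the last sum costs $o(1)$, uniformly in $\bfm'$. By the law of large numbers, the supremum of \eqref{eq:form} is at most
\[
\sup_{\bfa}\Bigl\{-\vartheta+\beta^2\|\bfa^\perp\|^2\nu(\tilde g-g)+\alpha^2\bigl(S+\nu((\tilde g-g)W^2)\bigr)\Bigr\}+o(1).
\]
Now $0\le\tilde g-g\le\vartheta g^2/(1-\vartheta)$, and $S<0$ by \eqref{eq:S}. For $\vartheta$ small, the bound is thus at most $-\vartheta\mathsf p/2+o(1)$. This proves (i).

We also have $-\nabla^2F(\bfm)\succeq G^{-1}-CI$. Taking a convex combination with (i) shows that the spectrum of $-G^{1/2}\nabla^2F(\bfm)G^{1/2}$ lies in a fixed compact subset of $(0,\infty)$. This matrix is a rank-two perturbation of $M(g)$, so (ii) follows from interlacing and Lemma~\ref{lem:det}.
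\end{proof}

\subsection{The conditional first moment}

\begin{lemma}\label{lem:cond}
Let $|u|$ and $\kappa\ge0$ be small enough. Uniformly in $\bfy^1\in\mc T$ and $\|\bfe\|\le2\eta\sqrt N$,
\[
\dE\bigl[\mc V\bigm|\nabla F(\bfm^1)=\bfe\bigr]\le\exp\bigl(N(\Sigma_{u,\kappa}+o_\eta(1))\bigr).
\]
\end{lemma}

\begin{proof}
\step{Step 1: a product bound.}
For $\bfy\in\mc T$, write $\bfm=r\bfm^1+\bfa$ with $\bfa\perp\bfm^1$, so that $|r|\le2$. Set
\[
v=\beta^2\|\bfa\|^2/N+\eta^2\in[\eta^2,\beta^2).
\]
Let $P$ be the projection on $(\bfm^1)^\perp$. By \eqref{eq:condJ}, conditionally,
\[
P\nabla F(\bfm)\overset d=P\tilde J\bfa-\mathbf b,\qquad\mathbf b=P\bigl(\bfk(\bfm)-r\bfk(\bfm^1)-r\bfe\bigr).
\]
We bound the factor of $\mathsf K$ in the direction of $\bfm^1$ by a constant and use \eqref{eq:Ja} for the others. This gives
\[
\dE\bigl[\mathsf K(\nabla F(\bfm))\bigm|\nabla F(\bfm^1)=\bfe\bigr]\le C_\eta(2\pi v)^{-N/2}\max_\omega\exp\Bigl(-\frac{\|\mathbf b-\omega\bfa\|^2}{2v}-\frac{N\omega^2}{2\beta^2}\Bigr).
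\]
The maximizer satisfies $|\omega|\le C/\eta$. Write it as $\omega=\beta^2\chi_\bfm+\Delta$. Then
\[
\mathbf b-\omega\bfa=\bfy-\Delta\bfm-r\bfy^1-r'\bfm^1-r\bfe
\]
for some $|r'|\le C(1+|\Delta|)$. Set $x^i=(ry^1_i+r'm^1_i,\ \Delta rm_i^1)\in\dR^2$. The conditional expectation of the integrand of $\mc V$ is therefore at most
\begin{equation}\label{eq:prod}
C_\eta\prod_{i=1}^Nw_{v,\Delta}(y_i,x^i_1+re_i).
\end{equation}
Since $\beta^2\|\bfa\|^2\le Nv$, we also have
\begin{equation}\label{eq:constraint}
\sum_i\Bigl[\frac{\Delta^2}{\beta^2}-\frac{(\Delta m_i-x^i_2)^2}v\Bigr]\ge0 .
\end{equation}
Split $\mc T$ into $O_\eta(N^4)$ cells on which $(v,\Delta,r,r')$ varies by at most $1/N$, and freeze these parameters at a cost $O_\eta(1)$ in the exponent. It remains to bound the integral of \eqref{eq:prod} over one cell. The neighborhood $K$ is chosen in Step~3, before $u$ and $\kappa$.

\step{Step 2: cells outside $K$.}
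If $\Delta\le0$, then $e^{-\Delta g}\le(1-\Delta g)e^{\Delta^2g^2/2}$, while $\beta^2\overline{g^2}\le1$ on $\mc T$. Changing variables to $y_i-\Delta m_i$, the integral is $O_\eta(1)$.

If $\Delta>0$ and $(v,\Delta)\notin K$, we use \eqref{eq:constraint} to insert the factor containing $c\in[0,4]$ in \eqref{def:A}. The integral is then at most $e^{N\overline\Theta(v,\Delta)+O_\eta(1)}$. By Assumption~\ref{ass}(c), both bounds are below $e^{N\Sigma_{u,\kappa}}$ for small $u,\kappa$ and large $N$.

\step{Step 3: cells in $K$.}
Here $v$ is bounded below and $r'$ is bounded, so removing $re_i$ from \eqref{eq:prod} costs $O(\eta N)$. Let $q_\nu=\nu(m^2)$ and $\lambda=T'(q_\nu)$. On $\mc T$, the average of $u\varphi+\lambda m^2$ is $u\nu(\varphi)+\lambda q_\nu+o_\eta(1)$. Set
\[
c=c_u(v,\Delta)+2v\lambda/\Delta^2>0,
\]
and let $\tilde A(x)$ be \eqref{def:A} with the extra term $\lambda m^2$ in the exponent. By \eqref{eq:constraint}, the integral is at most $e^{N(I+o_\eta(1))}$, where
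\[
I=\frac1N\sum_i\tilde A(x^i)-u\nu(\varphi)-\lambda q_\nu .
\]

By the choice of $c$, we have $\tilde A(0)=\Theta_u(v,\Delta)+\lambda q$ with $q=v/\beta^2$. The parameters of $\nu$ maximize $\Theta_u+T$ on $K$, so
\[
\tilde A(0)-u\nu(\varphi)-\lambda q_\nu\le\Sigma_{u,\kappa}+T(q_\nu)-T(q)+\lambda(q-q_\nu)\le\Sigma_{u,\kappa}+C|u|(q-q_\nu)^2 .
\]
Moreover $q_\nu-q=r^2q_\nu+o_\eta(1)$ and $r^2\le C\,\overline{|x|^2}$.

Next, let $A_*(x)=A(v_*,\Delta_*,c_*,x)$. Both $\tilde A$ and $A_*$ are even in $x$, and
\[
\nabla^2\tilde A=v^{-2}\mathrm{Cov}(y-\Delta m,\,c\Delta m)-v^{-1}\mathrm{diag}(1,c),
\]
where the covariance matrix is taken under the normalized integrand. On a strip $|x_2|\le C$, the variable $y-x_1$ has uniformly Gaussian tails under this measure. Since $\varphi$ is Lipschitz, the derivatives of the log-density in $(v,\Delta,c,u,\lambda)$ are $O(1+(y-x_1)^2)$. Thus the Hessians of $\tilde A$ and $A_*$ are uniformly close on the strip. Given $\vartheta>0$, Assumption~\ref{ass}(b) gives, for $K$, $u$ and $\kappa$ small,
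\[
\tilde A(x^i)-\tilde A(0)\le-\gamma_*\min(|x^i|^2,1)+\vartheta|x^i|^2 .
\]

Finally, $x^i$ is the image of $(y^1_i,m^1_i)$ under a linear map of bounded norm. The Gram matrix of $(y,m)$ in $L^2([-1,1],\nu_*)$ is positive definite, and the empirical measure of $\bfy^1$ is close to $\nu_*$. Hence $\overline{\min(|x|^2,1)}\ge\gamma'\,\overline{|x|^2}$, with $\gamma'>0$ depending only on $\beta$. Altogether,
\[
I\le\Sigma_{u,\kappa}+(C|u|+\vartheta-\gamma_*\gamma')\,\overline{|x|^2}+o_\eta(1).
\]
We conclude by choosing $\vartheta=\gamma_*\gamma'/2$, then $K$, then $u$ and $\kappa$.
\end{proof}

\subsection{Lower bound on the complexity}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
\step{Step 1: the two moments.}
Let $\mc V'\le\mc V$ be the same integral restricted to good points. For $\bfy\in\mc T$ and $\|\bfe\|\le2\eta\sqrt N$, we have $\log p_\bfm(\bfk+\bfe)=\log p_\bfm(\bfk)+O(\eta N)$. By Lemma~\ref{lem:id}, the pair $(v,\Delta)$ in \eqref{eq:density} is within $o_\eta(1)$ of the parameters of $\nu$. Comparing \eqref{eq:density} with the density of $\nu$,
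\[
e^{N\beta^2\chi_\bfm^2/2}p_\bfm(\bfk+\bfe)=e^{N(\Sigma_{u,\kappa}+o_\eta(1))}\prod_i\frac{\dd\nu}{\dd y}(y_i).
\]
Since $\nu^{\otimes N}(\mc T)\to1$ and $\int\mathsf K\to1$, Lemma~\ref{lem:good} shows that $\dE\mc V$ and $\dE\mc V'$ both equal $e^{N(\Sigma_{u,\kappa}+o_\eta(1))}$. By Lemma~\ref{lem:cond},
\[
\dE[\mc V'^2]\le\dE[\mc V^2]\le e^{N(2\Sigma_{u,\kappa}+o_\eta(1))}.
\]
By the Paley--Zygmund inequality, the set $\mc E$ of matrices $J$ for which $\mc V'\ge\frac12\dE\mc V'$ has probability at least $e^{-o_\eta(1)N}$.

\step{Step 2: from good points to local maxima.}
Let $J\in\mc E$, and let $J'$ be symmetric with $\|J'-J\|\le\eta'$. Denote by $F'$ the TAP free energy of $J'$. Let $\bfm$ be a good point contributing to $\mc V'$. If $\eta'\le\gamma/2$, then $\nabla^2F'\preceq-\frac\gamma2I$ on the ball of Lemma~\ref{lem:good}(i), and $\|\nabla F'(\bfm)\|\le(2\eta+\eta')\sqrt N$. For $\eta,\eta'$ small, the maximizer $\bfm^\star$ of $F'$ on the closure of this ball thus satisfies
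\[
\|\bfm^\star-\bfm\|\le4\gamma^{-1}(2\eta+\eta')\sqrt N<\tfrac12\rho\sqrt N .
\]
It is not on the boundary of the cube, where the entropy has infinite inward slope. So it is a strict local maximum of $F'$. By concavity and \eqref{eq:value}, its free energy and empirical measure are as required when $\eta,\eta'$ are small.

Two good points with the same $\bfm^\star$ are within $\rho\sqrt N$ of each other. By strict concavity, $\nabla F$ is injective on each fiber of $\bfm\mapsto\bfm^\star$. The change of variables formula gives
\[
\int_{\text{fiber}}\mathsf K(\nabla F(\bfm))\,|\det(G\nabla^2F(\bfm))|\,\dd\bfy\le1 .
\]
Summing over fibers and using Lemma~\ref{lem:good}(ii), there are at least $e^{-\eta N}\mc V'$ distinct points $\bfm^\star$.

\step{Step 3: concentration.}
In operator norm, $J$ is a $\beta\sqrt{2/N}$-Lipschitz function of a standard Gaussian matrix. By Step~1 and Gaussian concentration, the disorder lies with overwhelming probability within distance $\eta'$ of $\mc E$, where $\eta'\to0$ as $\eta\to0$. Since $\rho$ and $\gamma$ do not depend on $\eta$, Step~2 applies for $\eta$ small and proves the proposition.
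\end{proof}

\section{The Bray--Moore variational problem}\label{sec:var}

\subsection{Statement and a projection bound}

\begin{proposition}\label{prop:ass}
Assumption~\ref{ass} holds for $\beta>1$ close to $1$, and for $\beta$ large. The value $\Sigma_*$ has the asymptotics stated in Theorem~\ref{th:total}.
\end{proposition}

In this section constants do not depend on $\beta$. For $\Delta>0$, write $A=\frac{(c-1)\Delta^2}{2\beta^2}+\log Z$, where
\[
Z=\int e^{-\frac12(X_1^2+cX_2^2)-p}\frac{\dd y}{\sqrt{2\pi v}},\qquad X_1=\frac{y-\Delta m-x_1}{\sqrt v},\quad X_2=\frac{\Delta m-x_2}{\sqrt v},\quad p=\Delta g .
\]
Set $\theta(p)=1-(1-e^{-p})/p\in(0,1)$.

\begin{lemma}\label{lem:proj}
Let $c,p_0>0$. An interval on which $p\le p_0$ contributes at most $\sqrt{1+\theta(p_0)^2/c}$ to $Z$. An interval on which $p\ge p_0$ contributes at most $e^{-p_0}/(p_0\sqrt c)$.
\end{lemma}

\begin{proof}
Let $\theta=\theta(p_0)$ and $X=X_1+\theta X_2$. For $0\le p\le p_0$, convexity gives
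\[
e^{-p}\le1-p+\theta p=\sqrt v\,\frac{\dd X}{\dd y}.
\]
By Cauchy--Schwarz, $X_1^2+cX_2^2\ge X^2/(1+\theta^2/c)$. Changing variables to $X$ gives the first bound. For $p\ge p_0$, use $e^{-p}\le pe^{-p_0}/p_0$ and change variables to $X_2$.
\end{proof}

\subsection{Near the critical temperature}

\begin{proof}[Proof of Proposition \ref{prop:ass} for $\beta$ close to $1$]
Set $t=\frac12(1-\beta^{-2})\sim\beta-1$.

\step{Step 1: reduction to small $v$ and $\Delta$.}
Lemma~\ref{lem:proj} with $p_0=\Delta$ and $c=\frac12$ gives
\[
\overline\Theta(v,\Delta)\le\theta(\Delta)^2-\frac{\Delta^2}{4\beta^2}.
\]
The function $2\theta(\Delta)/\Delta=2\int_0^1(1-s)e^{-s\Delta}\dd s=1-\Delta/3+O(\Delta^2)$ is decreasing. Hence $\overline\Theta\le0$ for $\Delta\ge4t$, and from now on $\Delta\le4t$.

Let $\ell(p)=-\log(1-p)-p$. Changing variables to $z=X_1$,
\begin{equation}\label{eq:Zgauss}
Z=\dE\exp\bigl(\ell(p)-\tfrac c2X_2^2\bigr),\qquad z\sim\mc N(0,1).
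\end{equation}
Fix $v_0>0$, to be chosen below. For $v\ge v_0$, we have $\dE g^2\le1-\gamma(v_0)$ uniformly in $x_1$, with $\gamma(v_0)>0$. Taking $c=0$,
\[
A\le\frac{\Delta^2}2\bigl((1+O(t))(1-\gamma(v_0))-1+2t\bigr)\le0
\]
for $t$ small. So we may assume $v\le v_0$.

\step{Step 2: expansion.}
Let $c\in[\frac12,1]$. Parametrize $x$ by $(h,b)\in\dR^2$ through
\[
x_1=h-\Delta\tanh h,\qquad x_2=\Delta\tanh h+\sqrt v\,b .
\]
With $y=h+\sqrt v\,s$ and $\phi(s)=\Delta(\tanh(h+\sqrt v\,s)-\tanh h)/\sqrt v$, we have
\[
z=s-\phi,\qquad X_2=\phi-b,\qquad p=\phi',\qquad|\phi|\le2\Delta|z| .
\]
By \eqref{eq:Zgauss}, $\log Z\ge-2\Delta^2$ at $b=0$, while for $|b|\ge20\Delta$,
\[
\log Z\le-\tfrac14b^2+\Delta^2+2\Delta|b|+2\Delta^2b^2\le-\tfrac18b^2 .
\]
For $|b|\le20\Delta$, we have $\partial_b^2\log Z=-c+O(\Delta^2)$. So the maximum over $b$ is unique and nondegenerate. Denote it by $\Delta^2\Psi(h)$.

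For $|b|\le20\Delta$, the quantity $\Delta^{-2}\log Z$ is a smooth function of $(h,b/\Delta,\sqrt v,\Delta,c)$, including at $v=0$ and $\Delta=0$, with derivatives bounded uniformly in $h$. It is invariant under $(h,b)\mapsto(-h,-b)$ and under $(\sqrt v,b)\mapsto(-\sqrt v,-b)$. By the implicit function theorem, $\Psi$ is even in $h$ and smooth in $(h,v,\Delta,c)$, with bounded derivatives. The optimal $b$ vanishes if $h=0$ or $v=0$.

We compute $\Psi$ on the two axes. In the rest of this step and in the next one, $m$ and $g$ are evaluated at $h$. At $v=0$, $\phi(s)=\Delta gs$, so
\[
\Psi=\Delta^{-2}\Bigl(-\Delta g-\tfrac12\log\bigl((1-\Delta g)^2+c\Delta^2g^2\bigr)\Bigr)=\frac{1-c}2g^2+\Bigl(\frac13-c\Bigr)\Delta g^3+O(\Delta^2g^4).
\]
At $\Delta=0$, $\Psi=\frac12(Y-cV)$, where
\[
Y=\dE\tanh'(h+\sqrt vz)^2,\qquad V=v^{-1}\mathrm{Var}\tanh(h+\sqrt vz).
\]
With $a_n=\dE\tanh^{(n)}(h+\sqrt vz)$, the Hermite expansion gives
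\[
V=a_1^2+\tfrac v2a_2^2+O(v^2),\qquad Y-V=\tfrac v2a_2^2+\tfrac{v^2}3a_3^2+O(v^3).
\]
Now take $c=1-kv$ with $k\in[\frac{11}{10},2]$. By smoothness, the values on the two axes determine $\Psi$ up to $O(v\Delta)$. Hence
\begin{equation}\label{eq:Psi}
\Psi(h)=\frac v2g^2(k+2m^2)-\frac23\Delta g^3+O(v^2+v\Delta+\Delta^2g^4),
\end{equation}
and the first two $h$-derivatives of the remainder are $O(v^2+v\Delta+\Delta^2)$. At $h=0$ we have $a_1=1-v+O(v^2)$, $a_2=0$ and $a_3=-2+O(v)$. Therefore
\begin{equation}\label{eq:a}
\mathsf a(v,\Delta,k):=A(v,\Delta,1-kv,0)=\Delta^2\Bigl[\frac23v^2+kv(t-v)-\frac23\Delta+v^3R_1+v\Delta R_2+\Delta^2R_3\Bigr],
\end{equation}
where the $R_j$ are smooth in $(v,\Delta,k)$ and do not depend on $t$.

\step{Step 3: the best translation.}
For $k\in[\frac{11}{10},2]$,
\[
g^2(k+2m^2)=k-2(k-1)m^2+(k-4)m^4+2m^6\le k-\tfrac15m^2 .
\]
Suppose that $v\le\epsilon$ and $\Delta\le\epsilon v$. The terms of \eqref{eq:Psi} after the first then form an even function with $C^2$ norm $O(\epsilon v)$. Fixing $\epsilon$ small, we get
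\begin{equation}\label{eq:center}
\Psi(h)\le\Psi(0)-\tfrac1{20}v\tanh^2h .
\end{equation}
If instead $\Delta\ge\epsilon v$, take $k=2$. Then
\[
\Delta^{-2}A\le\Psi(h)-v(1-2t)\le-v\Bigl(\frac{m^2}{10}+\frac{\epsilon g^3}2\Bigr)+Cv(t+v)\le0,
\]
provided that $v_0\le\epsilon$ and $t$ are small enough. In summary, $\overline\Theta\le0$ outside the compact set $\mc R=\{0\le\Delta\le\epsilon v,\ v\le v_0\}$, and on $\mc R$,
\[
\overline\Theta\le\widehat\Theta:=\min_{k\in[11/10,2]}\mathsf a(\cdot,\cdot,k).
\]

\step{Step 4: the maximizer.}
By \eqref{eq:a} with $k=2$, positivity of $\widehat\Theta$ forces $v=O(t)$ and $\Delta=O(t^2)$. As $t\to0$, the function $t^{-6}\mathsf a(tv,t^2\Delta,k)$ converges locally in $C^2$ to
\[
\mathsf a_0(v,\Delta,k)=\Delta^2\bigl[\tfrac23v^2+kv(1-v)-\tfrac23\Delta\bigr].
\]
The function $\min_k\{\frac23v^2+kv(1-v)\}$ increases on $[0,1]$, where $k=\frac{11}{10}$, and decreases on $[1,\infty)$, where $k=2$. So $\min_k\mathsf a_0$ has the unique maximizer $(1,\frac23)$, with value $\frac8{81}$. Every maximizer of $\widehat\Theta$ thus satisfies $v\sim t$ and $\Delta\sim\frac23t^2$.

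Since $\mathsf a$ is strictly convex in $k$, the minimizing $k$ is unique, and $\widehat\Theta$ is differentiable with gradient $(\partial_v\mathsf a,\partial_\Delta\mathsf a)$. At a maximizer, $\partial_v\mathsf a=0$ forces $k\to\frac43$. So $k$ is interior and we have a critical point of $\mathsf a$. At $(1,\frac23,\frac43)$,
\[
\partial_k^2\mathsf a_0=\partial_k\partial_\Delta\mathsf a_0=0,\qquad\partial_k\partial_v\mathsf a_0=-\tfrac49,\qquad\partial_\Delta^2\mathsf a_0=-\tfrac43 ,
\]
so the Hessian of $\mathsf a_0$ is invertible. For small $t$, the maximizer $(v_*,\Delta_*)$ of $\widehat\Theta$ is therefore unique. It gives a nondegenerate critical point of $A$ with $1-c_*\sim\frac43t$ and $\Sigma_*\sim\frac8{81}t^6$.

Property (c) follows from Step~3 and the continuity of $\widehat\Theta$ on $\mc R$. Property (b) follows from \eqref{eq:center} and the bounds in $b$ of Step~2. For (a), note that $y/\sqrt t$ converges under $\nu_*$ to a standard Gaussian, with all its moments. Also $\tau=O(t)$ and $m^3(m-gy)\ge0$. So the bracket in \eqref{eq:Plefka} is at least $(\frac43+o(1))t^2>0$.
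\end{proof}

\subsection{Low temperature}

We start with the limiting problem. For $d,c>0$ and $x\in\dR^2$, let
\[
Z_\infty(d,c,x)=e^{-\frac c2(d-x_2)^2}\Phi(d+x_1)+e^{-\frac c2(d+x_2)^2}\Phi(d-x_1).
\]
Let $d_*$ be the maximizer of the strictly log-concave function $2e^{-d^2/2}\Phi(d)$, and let $Z_*$ be its maximum. Then $d_*=\Phi'(d_*)/\Phi(d_*)=0.506\ldots$ and $Z_*\ge2e^{-1/8}\Phi(\frac12)>1.22$.

\begin{lemma}\label{lem:zero}
We have $Z_\infty(d,1,x)\le Z_*$, with equality only at $(d,x)=(d_*,0)$. At this point, the Hessian in $x$ is negative definite.
\end{lemma}

\begin{proof}
Let $E(h)=\max_{a\in\dR}e^{-a^2/2}\Phi(a+h)$. With $h=x_1+x_2$, we have $Z_\infty(d,1,x)\le E(h)+E(-h)$. The maximizer in $E(h)$ satisfies $a=\Phi'(s)/\Phi(s)$, where $s=a+h$. By the envelope theorem,
\[
\sqrt{2\pi}\,E'(h)=e^{-(a^2+s^2)/2}=e^{-(h^2+(s+a)^2)/4}.
\]
Now $h=s-\Phi'(s)/\Phi(s)$ is increasing in $s$. The quantity $s+a=s+\Phi'(s)/\Phi(s)$ is the mean of a $\mc N(s,1)$ variable conditioned to be positive, so it is positive and strictly increasing in $s$. Hence $E'(h)<E'(-h)$ for $h>0$, and $E(h)+E(-h)<2E(0)=Z_*$ for $h\ne0$. Equality thus requires $h=0$ and $d\pm x_2=d_*$.

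The Hessian of $\log Z_\infty(d_*,1,\cdot)$ at $0$ is $\Gamma-I$, where $\Gamma$ is the covariance matrix of $\pm(z,d_*)$, with a uniform sign and $z$ a standard Gaussian conditioned on $z>-d_*$. This matrix is positive definite, and its trace is $1-d_*\Phi'(d_*)/\Phi(d_*)+d_*^2=1$. Hence $\Gamma\prec I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ass} for large $\beta$]
We use the variables $q=v/\beta^2$ and $d=\Delta/\sqrt v$.

\step{Step 1: reduction to a compact set.}
If $\Delta\le\beta/10$, Lemma~\ref{lem:proj} with $c=4$ gives
\[
\overline\Theta\le\tfrac3{200}+\tfrac12\log\tfrac54<0.13 .
\]
Let $\Delta\ge\beta/10$, so that $d\ge1/10$, and take $c=1$ and $p_0=2.2$. The set $\{p\le p_0\}$ consists of two half-lines, on which $\pm\Delta m\ge\Delta-p_0\ge\Delta/2$. So $|X_2|\ge d/2$ on one of them. By Lemma~\ref{lem:proj} with $c=\frac12$, that half-line contributes at most $\sqrt3e^{-d^2/16}$. The other half-line and the middle interval contribute at most
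\[
\sqrt{1+\theta(2.2)^2}+\frac{e^{-2.2}}{2.2}<1.165+0.051 .
\]
Hence $Z\le1.217$ for $d\ge d_1$, an absolute constant. It follows that $\overline\Theta\le\log1.217<\log Z_*$ unless $d\in[1/10,d_1]$ and $q\in[q_1,1]$, where $q_1=(10d_1)^{-2}$.

\step{Step 2: passing to the limit.}
With $y=\sqrt v\,s$ and $x=\sqrt v\,\hat x$,
\[
Z=\int\exp\Bigl(-\frac12(s-dm-\hat x_1)^2-\frac c2(dm-\hat x_2)^2-\Delta g\Bigr)\frac{\dd s}{\sqrt{2\pi}} .
\]
Replacing $m$ by $\mathrm{sign}(s)$ and $\Delta g$ by $0$ gives $Z_\infty(d,c,\hat x)$. Let $(q,d,c)$ range over a compact subset of $(0,\infty)^3$. On $|y|\ge2\log\beta$, this replacement changes the integral and its first two derivatives in $(q,d,c,\hat x)$ by $o(1)$. The complement has length $O(\beta^{-1}\log\beta)$ in $s$, and there the integrands and these derivatives are $O(\log^2\beta)$. So $Z\to Z_\infty$ in $C^2$ as $\beta\to\infty$, uniformly in $\hat x\in\dR^2$.

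The functions $Z$ and $Z_\infty$ are even in $\hat x$, and $\limsup_{|\hat x|\to\infty}Z_\infty\le1$. By Lemma~\ref{lem:zero}, there are $\epsilon,\gamma>0$ such that the following holds for large $\beta$. On $\mc R=\{q_1\le q\le1,\ |d-d_*|\le\epsilon\}$ and for $|c-1|\le\epsilon$,
\begin{equation}\label{eq:centerlow}
A(v,\Delta,c,x)\le A(v,\Delta,c,0)-\gamma\min(|\hat x|^2,1),
\end{equation}
while $\overline\Theta\le\log Z_*-\gamma$ outside $\mc R$. In particular, on $\mc R$,
\[
\overline\Theta\le\widehat\Theta:=\min_{|c-1|\le\epsilon}A(\cdot,\cdot,c,0).
\]

\step{Step 3: the maximizer.}
At $x=0$, the function $A$ converges in $C^2$ to
\[
A_\infty(q,d,c)=\tfrac12(c-1)(q-1)d^2-\tfrac12d^2+\log(2\Phi(d)).
\]
So the maximizers of $\widehat\Theta$ on $\mc R$ tend to $(q,d)=(1,d_*)$, and the maximum tends to $\log Z_*$. As before, the minimizing $c$ is unique, and
\[
\partial_q\widehat\Theta=\partial_qA=\tfrac12(c-1)d^2+o(1).
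\]
At $q=1$, we have $\partial_cA=\frac12d^2(1-\nu(m^2))>0$, so $c=1-\epsilon$ and $\partial_q\widehat\Theta<0$. A maximizer therefore has $q<1$, and $\partial_q\widehat\Theta=0$ forces $c\to1$. Thus it yields a critical point of $A$ close to $(1,d_*,1)$. At that point,
\[
\partial_q^2A_\infty=\partial_q\partial_dA_\infty=0,\qquad\partial_q\partial_cA_\infty=\tfrac12d_*^2,\qquad\partial_d^2A_\infty<0,
\]
so the Hessian of $A_\infty$ is invertible. This gives uniqueness and nondegeneracy, as well as (c) and $\Sigma_*\to\log Z_*$. Property (b) follows from \eqref{eq:centerlow}.

Finally, $\sqrt{v_*}$ and $\Delta_*$ are of order $\beta$, and the density of $\nu_*$ is at most $C\beta^{-1}e^{-\Delta_*g}$. For $j=1,2$,
\begin{equation}\label{eq:gmom}
\nu_*(g^j)\le\frac C\beta\int_{-1}^1(1-m^2)^{j-1}e^{-\Delta_*(1-m^2)}\dd m\le C\beta^{-j-1}.
\end{equation}
The case $j=2$ gives (a).
\end{proof}

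\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{th:total} and \ref{th:level}]
By Proposition~\ref{prop:ass}, Assumption~\ref{ass} holds. Choose $u_0$ so small that Propositions~\ref{prop:upper} and~\ref{prop:lower} apply, and that $\Lambda''>0$ and $\Sigma_{u,0}>0$, for $|u|<u_0$. For $f=\Lambda'(u)$, convexity and \eqref{eq:env} give $\Sigma(f)=\Sigma_{u,0}$.

By Proposition~\ref{prop:upper}, with overwhelming probability,
\[
\mc N_\ve(f)\le1+\exp\bigl(N(\Lambda(u)-uf+|u|\ve+\delta/2)\bigr),
\]
and the case $u=0$ bounds $\mc N$. The lower bounds follow from Proposition~\ref{prop:lower}, since $f_{u,\kappa}\to f$ and $\Sigma_{u,\kappa}\to\Sigma(f)$ as $\kappa\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
We have $F_\TAP\le F$, with equality at replica-symmetric points. So a replica-symmetric critical point of $F_\TAP$ solves \eqref{eq:TAP}, and the upper bound follows.

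For the lower bound, consider the diffusion $\dd X_r=\beta^2\tanh X_r\,\dd r+\beta\,\dd B_r$ on $[q_\bfm,1]$, started from the empirical law of $\bfy$, and set $Q(r)=\dE\tanh^2X_r$. By the first-order optimality condition \cite[Appendix B.2]{Bou1}, the point $\bfm$ is replica symmetric if $Q(r)\le r$ on $[q_\bfm,1]$. We have $Q(q_\bfm)=q_\bfm$, and It\^o's formula gives
\[
Q'=\beta^2\dE g(X_r)^2,\qquad Q''=\beta^4\dE[(4m^2g^2-2g^3)(X_r)]\le\beta^4(10Q-2).
\]
So it suffices that $\max Q'<1$, which is an open condition on the empirical law of $\bfm$. We check it for the initial law $\nu_*$.

For $\beta$ close to $1$, $Q'$ starts below $1$ by Assumption~\ref{ass}(a) and decreases as long as $Q\le\frac15$. Afterwards $Q'\le\beta^2(1-Q)\le\frac45\beta^2<1$. For large $\beta$, \eqref{eq:gmom} gives $\beta^2(1-q)\le C$. Since $g(y+s)\le e^{2|s|}g(y)$, we get $Q'\le C\beta^2\nu_*(g^2)\le C/\beta$.

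Hence, for small $u,\kappa,\delta$, we have $F_\TAP=F$ in a neighborhood of each local maximum given by Proposition~\ref{prop:lower}.
\end{proof}

\appendix

\section{Random matrix computations}

\begin{lemma}\label{lem:SF}
Let $(\bfa_j,\psi_j)_j$ be a deterministic family with $\bfa_j\in\dR^N$, $\|\bfa_j\|\le1$ and $\sup_j\psi_j<\infty$. Then
\[
\dE\sup_j\bigl\{\langle\bfa_j,\tilde J\bfa_j\rangle+\psi_j\bigr\}\le\dE\sup_j\bigl\{2\beta N^{-1/2}\|\bfa_j\|\langle\bfz,\bfa_j\rangle+\psi_j\bigr\},
\]
and both suprema have sub-Gaussian fluctuations of order $N^{-1/2}$.
\end{lemma}

\begin{proof}
Between $\bfa$ and $\bfa'$, the variance of the increment on the right exceeds that on the left by
\[
\frac{2\beta^2}N\Bigl[(\|\bfa\|^2-\|\bfa'\|^2)^2+2(\|\bfa\|\|\bfa'\|-\langle\bfa,\bfa'\rangle)^2\Bigr]\ge0 .
\]
The claims follow from the Sudakov--Fernique inequality and Gaussian concentration.
\end{proof}

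Recall $M(g)$ from \eqref{def:M}. The next two lemmas are versions of known determinant estimates \cite{Ple,FMM,BCG,Bou1}, with the uniformity that we need.

\begin{lemma}\label{lem:det}
For $\mathsf p>0$ there is $\gamma>0$ such that, uniformly in $g\in(0,1]^N$ with $\beta^2\overline{g^2}\le1-\mathsf p$, with probability tending to $1$,
\[
M(g)\succeq\gamma I,\qquad\frac1N\log\det M(g)=\frac{\beta^2}2\overline g^{\,2}+o(1).
\]
\end{lemma}

\begin{proof}
Let $M'=G^{-1}+\beta^2\overline gI-\tilde J$, so that $M(g)=G^{1/2}M'G^{1/2}$. Let $\tilde g=g/(1-\vartheta g)$. Lemma~\ref{lem:SF} and completion of the square give, for $\vartheta$ small,
\[
\lambda_{\max}(-M')\le-\vartheta+\beta^2\overline{(\tilde g-g)}+o(1)\le-\vartheta\mathsf p/2 .
\]
Since also $M'\succeq G^{-1}-3\beta I$, a convex combination gives $M(g)\succeq\gamma I$.

Replacing $g_i$ by $\max(g_i,\epsilon)$ changes $M(g)$ by $O(\sqrt\epsilon)$ in norm. So we may assume that $g_i\ge\epsilon$, and by compactness that the empirical law of $g$ converges. The spectral measure of $M'$ then converges to the free convolution of the law of $1/g+\beta^2\overline g$ with the semicircle law of variance $\beta^2$. Since $\beta^2\overline{g^2}<1$, its subordination function at $0$ equals $\beta^2\overline g$, and its logarithmic potential at $0$ is $-\overline{\log g}+\beta^2\overline g^{\,2}/2$; see \cite[Section 2.4 and Appendix C.2]{Bou1}. The spectrum of $M'$ stays in a compact subset of $(0,\infty)$, so the claim follows.
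\end{proof}

\begin{lemma}\label{lem:detupper}
Let $R$ be a random matrix with rank at most $2$ and $\|R\|\le C(1+\|\tilde J\|)$. Uniformly in $g\in(0,1]^N$ and $B\ge0$,
\[
\frac1N\log\dE|\det(M(g)+R)|\le\frac{(\beta^2\overline g-B)^2}{2\beta^2}+\overline{\log(1+Bg)}+o(1).
\]
\end{lemma}

\begin{proof}
For $\alpha\ge1$, set $\Omega_\alpha(B)=(\beta^2\overline g-B)^2/(2\beta^2)+\overline{\log(\alpha+Bg)}$. Let $\alpha>1$. The derivative $\Omega_\alpha'$ is convex, equals $-\overline g(1-1/\alpha)$ at $0$, and is positive at $\beta^2\overline g$. So $\Omega_\alpha$ is minimized on $[0,\infty)$ at some $B_*\in(0,\beta^2\overline g)$, and
\[
\Omega_\alpha''(B_*)\ge-\Omega_\alpha'(0)/B_*\ge(1-1/\alpha)/\beta^2 .
\]
In terms of $\hat g=g/(\alpha+B_*g)$, these facts read $\beta^2\overline{\hat g}=\beta^2\overline g-B_*$ and $\beta^2\overline{\hat g^2}\le1/\alpha$. Hence
\[
M(g)+(\alpha-1)I=(\alpha I+B_*G)^{1/2}M(\hat g)(\alpha I+B_*G)^{1/2}.
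\]
By Lemma~\ref{lem:det}, with probability tending to $1$, this matrix is positive definite with log-determinant $N\min\Omega_\alpha+o(N)$.

Fix $\delta\in(0,1)$ and let $U=\sum_j\log\max(|\lambda_j|,\delta)$, where the $\lambda_j$ are the eigenvalues of $M(g)$. The case $\alpha=1+\delta$ gives $\lambda_j\ge-\delta$, so that $\max(|\lambda_j|,\delta)\le\lambda_j+2\delta$. The case $\alpha=1+2\delta$ then shows that the median of $U$ is at most $N(\Omega_1(B)+2\delta)+o(N)$. By the Hoffman--Wielandt inequality, $U$ is a $C/\delta$-Lipschitz function of the underlying standard Gaussians, so its fluctuations are sub-Gaussian of order $1/\delta$. Weyl's inequalities for singular values give
\[
|\det(M(g)+R)|\le\delta^{-2}\|M(g)+R\|^2e^U .
\]
We conclude by the Cauchy--Schwarz inequality, letting $N\to\infty$ and then $\delta\to0$.
\end{proof}

\end{document}
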